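\documentclass[12pt]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,a4wide,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\al}{\textup{al}}
\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\Kconn}{K(\varepsilon_A)}
\newcommand{\KEnd}{K(\operatorname{End} A)}
\newcommand{\Rss}{R^{\textup{ss}}}
\newcommand{\Rfold}{R^{\textup{fold}}}
\newcommand{\Rtri}{R^{\textup{tri}}}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\MT}{MT}
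\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{setup}[equation]{Setup}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\title[The structure of connected monodromy fields]{The structure of connected monodromy fields of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Abelian varieties, $\ell$-adic monodromy groups, component groups, Frobenius tori, reflex fields}

\begin{document}

\begin{abstract}
Let $A$ be an abelian variety over a number field. We prove that, once the roots of a single generic Frobenius polynomial are adjoined, the connected monodromy field of $A$ becomes abelian over its endomorphism field. If the geometric endomorphism algebra has centre $\Q$, the two fields become equal. In every dimension we determine the finite groups that occur as the component group of the $\ell$-adic monodromy of an abelian variety with geometric endomorphism ring $\Z$; none has order divisible by $4$. In contrast, for varieties with definite quaternionic multiplication, every finite group is the Galois group of the connected monodromy field over the endomorphism field. None of these results assumes the Mumford--Tate conjecture.
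\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $A$ be an abelian variety of dimension $g\geq 1$ over a number field $K\subset\C$. For a prime $\ell$, let $G_\ell$ be the Zariski closure of the image of $\Gal_K$ acting on the Tate module $V_\ell(A)$. By a theorem of Serre \cite[no.~133]{Serre}, the kernel of $\Gal_K\to\pi_0(G_\ell)$ does not depend on $\ell$. Its fixed field $\Kconn$ is the \defi{connected monodromy field}. It contains the field of definition $\KEnd$ of the geometric endomorphisms of $A$. We put
\[
\Phi_A=\Gal(\Kconn\,|\,K)\simeq\pi_0(G_\ell),\qquad \Psi_A=\Gal(\Kconn\,|\,\KEnd).
\]
Thus $\Psi_A$ is the part of the component group that endomorphisms do not detect.

Cantoral-Farf\'an--Lombardo--Voight \cite[\S1.1]{CLV} ask under what conditions $\Psi_A$ is trivial. In each even dimension $g\geq4$ they construct Jacobians over $\Q$ with definite quaternionic multiplication whose endomorphism field is $\Q(i)$ and whose connected monodromy field is $\Q(\zeta_8)$. The second field stays the same as the Jacobian varies generically in its family. This raises two general questions: where does the extension $\Kconn\supseteq\KEnd$ come from, and which groups $\Psi_A$ can occur?

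\subsection{Results}

Write $B=\End(A^{\al})\otimes\Q$, and let $Z$ be the centre of $B$. For a prime $\frakp$ of good reduction, let $L_\frakp$ be the splitting field over $\Q$ of the characteristic polynomial of Frobenius, and let $\Lambda_\frakp\leq L_\frakp^\times$ be the group generated by its roots. Call $\frakp$ \defi{generic} if the rank of $\Lambda_\frakp$ equals the rank of $G_\ell^0$. Outside a set of density $0$, every prime that splits completely in $\Kconn$ is generic. Finally, the \defi{reflex field} $E\subset\C$ of $A$ is the field of definition of the conjugacy class of the Hodge cocharacter in the Mumford--Tate group $\MT(A)$.

Our first theorem bounds the connected monodromy field in terms of these fields.

\begin{theorem}\label{thm:field}
Let $A$ be an abelian variety over a number field $K$, and let $\frakp$ be a generic prime.
\begin{enumerate}
\item[(a)] We have $\KEnd\, E\subseteq\Kconn$.
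\item[(b)] For $L=L_\frakp$, the extension $\Kconn L\supseteq\KEnd L$ is abelian. Its exponent divides $2$ if $A^{\al}$ has no factor of Type IV, and it is trivial if $Z=\Q$.
\item[(c)] If $A$ satisfies the Mumford--Tate conjecture, then \textup{(b)} also holds for $L=E$.
\end{enumerate}
\end{theorem}

Part (a) is classical in substance; the main assertion is (b). When $Z=\Q$ we obtain, unconditionally,
\begin{equation}\label{eq:sandwich}
\KEnd\, E\ \subseteq\ \Kconn\ \subseteq\ \KEnd\, L_\frakp ,
\end{equation}
and the first inclusion is an equality if the Mumford--Tate conjecture holds for $A$. In that case $\Psi_A$ is trivial if and only if $\KEnd$ contains the reflex field.

Our second theorem is a complete list of component groups for abelian varieties without extra endomorphisms.

\begin{theorem}\label{thm:EndZ}
Let $g\geq1$ and let $\Phi$ be a finite group. There is an abelian variety $A$ of dimension $g$ over a number field with $\End A^{\al}=\Z$ and $\Phi_A\simeq\Phi$ if and only if one of the following holds:
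\begin{enumerate}
\item[(i)] $\Phi$ has odd order $n$, and $2g$ is the $n$th power of an integer;
\item[(ii)] $\Phi\simeq\Phi'\times\Z/2\Z$ with $\Phi'$ of odd order $n$, and $2g=\binom{2k}{k}^r$, where $k\geq3$ is odd and $r$ is an odd multiple of $n$.
\end{enumerate}
\end{theorem}

For instance, $\Z/4\Z$, $(\Z/2\Z)^2$ and $S_3$ occur in no dimension. The dimensions in which a nontrivial group occurs are
\[
g=4,\ 10,\ 16,\ 32,\ 64,\ 108,\ 126,\ \ldots,
\]
which are exactly those excluded in Pink's theorem \cite[Theorem 5.14]{Pink} that $\End A^{\al}=\Z$ forces $G_\ell=\GSp_{2g}$.

For definite quaternionic multiplication there is no restriction on the group, only on its size relative to the dimension.

\begin{theorem}\label{thm:typeIII}
\leavevmode
\begin{enumerate}
\item[(a)] Every finite group is isomorphic to $\Psi_A$ for some abelian variety $A$ over a number field such that $B$ is a definite quaternion algebra over $\Q$. One can take $A$ to satisfy the Mumford--Tate conjecture.
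\item[(b)] For every $A$ with $Z=\Q$ we have $\#\Psi_A\leq\log_2(2g)$. If $B$ is a quaternion algebra over $\Q$, then $\#\Psi_A\leq\log_2 g$.
\end{enumerate}
\end{theorem}

By Theorem~\ref{thm:EndZ}, the first bound in (b) is attained whenever $\log_2(2g)$ is an odd integer. The fourfolds of \cite{CLV} attain the second.

\subsection{Context and discussion}

Banaszak--Kedlaya \cite[Theorem 6.10]{BK} showed that $\Psi_A$ is trivial for $g\leq3$. Silverberg--Zarhin \cite{SZ} produced nontrivial examples by twisting varieties with an action of a CM field. For simple $A$ of Type III and fully of Lefschetz type, $\Psi_A$ is an elementary abelian $2$-group, of order at most $2$ if $Z=\Q$; see Banaszak--Cantoral-Farf\'an \cite{BC} and \cite[\S2.3]{CLV}. Theorem~\ref{thm:typeIII} shows that no such restriction survives without the Lefschetz hypothesis.

For CM abelian varieties $\Psi_A$ is abelian. The field $\Kconn$ was determined for Fermat Jacobians by Gallese--Goodson--Lombardo \cite{GGL}, and it is described by periods in the general CM case by Gallese--Lombardo \cite{GL}. Bouchet--Hanselman--Pieper--Schiavone \cite{BHPS} found explicit fourfolds of Mumford type over $\Q$, which illustrate the first nontrivial case of Theorem~\ref{thm:EndZ} (Example~\ref{ex:BHPS}). Frobenius splitting fields were used by Costa--Lombardo--Voight \cite{CoLV} to recover $Z$, assuming the Mumford--Tate conjecture. We know of no earlier example with $\Psi_A$ nonabelian.

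Our results have three limitations. The exact formula $\Kconn=\KEnd E$ for $Z=\Q$ is proved only under the Mumford--Tate conjecture. For $Z\neq\Q$ we do not determine the abelian extension that remains in Theorem~\ref{thm:field}(b); the twists in \cite{SZ} belong to this layer. In the existence statements we do not prescribe the ground field.

\subsection{Strategy of proof}

The upper bounds rest on Serre's Frobenius tori \cite[no.~133]{Serre} and on the comparison of Newton and Hodge--Tate cocharacters used by Pink \cite{Pink}. We apply these tools in an arbitrary component $\gamma$ of the monodromy group. If $\gamma$ acts nontrivially on the Dynkin diagram, then the Frobenius eigenvalues at a general prime in $\gamma$ form a folded weight diagram, in which some points are not vertices. The directions of the folding can be read off from the eigenvalues, so they are stable under $\Gal_\Q$. By Kronecker's theorem the $p$-adic valuation cannot vanish in all of these directions. On the other hand, $p$-adic Hodge theory confines the valuation to the factors seen by the Hodge--Tate cocharacter. Comparing these two facts gives all of our unconditional upper bounds.

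The examples lie on Shimura varieties obtained from Mumford's corestriction construction \cite{Mumford} and its variants. We descend the generic abelian variety to a field that does not contain the reflex field. The idea of such a descent goes back to Doi--Naganuma \cite{DN} for Shimura curves, and it belongs to the theory of conjugates of Shimura varieties \cite{MS}. We give a direct argument from Deligne's theorem on absolute Hodge classes.

\subsection{Organization}

Section~\ref{sec:prelim} collects facts on monodromy groups and minuscule representations. In section~\ref{sec:frob} we study Frobenius elements in a fixed component. Section~\ref{sec:bounds} proves Theorem~\ref{thm:field} and the restrictions in the other two theorems. Section~\ref{sec:descent} contains the descent. In section~\ref{sec:proof} we finish the proofs and discuss two examples.

\section{Preliminaries}\label{sec:prelim}

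\subsection{Notation}

We fix embeddings $\Q^{\al}\hookrightarrow\Q_\ell^{\al}$, and write $\ord_\ell$ for the valuation with $\ord_\ell(\ell)=1$. The finite adeles of $\Q$ and of a number field $F$ are $\A_f$ and $\A_{F,f}$. A \defi{factor} of a connected reductive group is a simple factor of its adjoint group over an algebraically closed field. The conjugacy class of a cocharacter $\mu$ is $[\mu]$, and its projection to a factor $H$ is $\mu_H$. The \defi{direction} of a polytope is the vector space spanned by differences of its points. A polytope counts as one of its own faces, and a segment counts as a cube.

\subsection{Monodromy groups}\label{sec:monodromy}

We use the following results.
\begin{itemize}
\item The group $G_\ell^0$ is reductive, with commutant $B\otimes\Q_\ell$ (Faltings \cite{Faltings}).
\item It contains the homotheties (Bogomolov \cite{Bogomolov}) and is contained in $\MT(A)_{\Q_\ell}$ (Deligne \cite{Del82}).
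\item Its factors are of classical type, and their nonzero highest weights in $V_\ell(A)$ are minuscule (Pink \cite[Corollary 5.11]{Pink}). The same holds for $\MT(A)$ \cite[\S1.3]{Del79}.
\end{itemize}

Suppose $K=\KEnd$, and put $G=G_\ell\times\Q_\ell^{\al}$. Then $G$ commutes with $B$. For each homomorphism $i\colon Z\to\Q^{\al}$, the $i$-eigenspace of $V_\ell(A)\otimes\Q_\ell^{\al}$ is therefore a multiple of a representation $W_i$ of $G$, and $W_i$ is irreducible under $G^0$ by Faltings's theorem. As a representation of the derived Lie algebra, $W_i$ is a tensor product $\bigotimes_H W_{i,H}$ over the factors $H$, with each $W_{i,H}$ trivial or minuscule.

\begin{lemma}\label{lem:inner}
Suppose $K=\KEnd$. The subgroup of $\pi_0(G)$ acting trivially on the Dynkin diagram of $G^0$ is abelian. It is killed by $2$ if $A^{\al}$ has no factor of Type IV, and it is trivial if $Z=\Q$.
\end{lemma}

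\begin{proof}
The centre of $G^0$ acts by scalars on each $W_i$, so it is central in $G$. A component acting trivially on the diagram therefore acts on $G^0$ by inner automorphisms, and contains an element $z$ centralising $G^0$. By Schur's lemma $z\in(Z\otimes\Q_\ell^{\al})^\times$, which is a commutative group. If $Z=\Q$, then $z$ is a homothety and lies in $G^0$. If there is no factor of Type IV, the Rosati involution fixes $z$. Since $z$ is a symplectic similitude, $z^2$ is then a homothety.
\end{proof}

\subsection{Minuscule representations}\label{sec:minuscule}

The weights of a minuscule representation have multiplicity one and are the vertices of their convex hull. For the classical types the list is as follows.
\[
\begin{array}{c|c|c}
\text{type}&\text{representation}&\text{convex hull}\\ \hline
A_n\ (n\geq1)&\bigwedge^j(\text{standard})&\text{hypersimplex}\\
B_n\ (n\geq2)&\text{spin}&\text{cube}\\
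C_n\ (n\geq3),\ D_n\ (n\geq4)&\text{standard}&\text{cross-polytope}\\
D_n\ (n\geq4)&\text{half-spin}&\text{half-cube}
\end{array}
\]
Up to triality, there are only two cases in which a nontrivial diagram automorphism fixes the highest weight. In both, this automorphism is unique and has order $2$. We record the restrictions of the weights to the subtorus that it fixes.
\begin{enumerate}
\item[(F1)] Type $A_{2k-1}$ on $\bigwedge^k$, with $k\geq2$. The restricted weights are the vectors in $\{0,\pm1\}^k$ with an even number of zero entries. Their convex hull is a cube. The representation is symplectic for odd $k$ and orthogonal for even $k$.
\item[(F2)] Type $D_n$ on the standard representation, with $n\geq4$. The restricted weights are $0,\pm e_1,\dots,\pm e_{n-1}$. Their convex hull is a cross-polytope. The representation is orthogonal.
\end{enumerate}
Each polytope mentioned in this subsection either is a cube, or has dimension at least $2$ and only triangles as $2$-dimensional faces.

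\begin{lemma}\label{lem:rigid}
Let a connected reductive group act faithfully on a direct sum of irreducible representations $W_i=\bigotimes_H W_{i,H}$, with each $H$ classical and each $W_{i,H}$ trivial or minuscule. Let $\mu$ be a cocharacter whose weights on all the $W_i$ lie in $\{0,1\}$.
\begin{enumerate}
\item[(a)] For each $i$, at most one factor $H$ has both $W_{i,H}$ and $\mu_H$ nontrivial.
\item[(b)] Let $\theta$ be an automorphism of the group that fixes $[\mu]$ and the isomorphism class of each $W_i$. Then $\theta$ stabilises every factor $H$ with $\mu_H$ nontrivial, and acts trivially on its Dynkin diagram.
\end{enumerate}
\end{lemma}

\begin{proof}
Call the difference between the largest and smallest weights of $\mu_H$ on $W_{i,H}$ its width. It is a positive integer when both are nontrivial. Widths add in tensor products, so there is at most one such $H$, and its width is $1$. This proves (a).

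For (b), choose $i$ with $W_{i,H}$ nontrivial. By (a), $\theta$ stabilises $H$. If it acts nontrivially on the diagram, then we are in case (F1) or (F2), and the dominant representative of $\mu_H$ is fixed by the diagram involution. In case (F1) it has the form $(a_1,\dots,a_k,-a_k,\dots,-a_1)$, with the $a_j\geq0$ all in $\Z$ or all in $\frac12+\Z$. Its width is $2\sum a_j\geq2$. In case (F2) it has the form $(a_1,\dots,a_{n-1},0)$ with $a_j\in\Z$, and its width is $2a_1\geq2$. Both are impossible.
\end{proof}

\section{Frobenius elements in a fixed component}\label{sec:frob}

Throughout this section we assume $K=\KEnd$ and fix $\gamma\in\Phi_A$. We view $\gamma$ as a component of $G=G_\ell\times\Q_\ell^{\al}$, for any $\ell$.

\subsection{Folded weights}\label{sec:folded}

Let $s\in\gamma$ be semisimple. By Steinberg \cite[Theorem 7.5]{Steinberg}, $s$ normalises a Borel subgroup of $G^0$ and a maximal torus $T$ inside it. Let $S$ be the identity component of the centraliser of $s$ in $T$. A power of $s$ that lies in $G^0$ lies in $T$, so $s^n\in S$ for some $n\geq1$.

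Put $R=X^*(S)\otimes\Q$. This is the space of coinvariants for the action of $\gamma$ on the characters of the based root datum, so its dimension does not depend on $s$. It decomposes as
\[
R=R_0\oplus\Rss,\qquad \Rss=\bigoplus_O R_O,
\]
where $R_0$ comes from the centre and $O$ runs over the orbits of $\langle\gamma\rangle$ on the factors of $G^0$. Each $R_O$ is nonzero. Call $O$ \defi{folded} if $\gamma$ acts nontrivially on the union of the Dynkin diagrams of its members.

Let $\Omega_i\subset R$ be the set of weights of $S$ on $W_i$, and let $\Pi_i$ be its convex hull. The tensor decomposition of $W_i$ gives
\[
\Omega_i=\{c_i\}\times\prod_O\Omega_{i,O},\qquad \Pi_i=\{c_i\}\times\prod_O\Pi_{i,O},
\]
with $c_i\in R_0$. Since $W_i$ is stable under $s$, the members of $O$ act on it either all trivially or all nontrivially. In the second case let $t=\#O$ and $H\in O$. Then $\Omega_{i,O}$ is the $t$-fold sumset of a set $\Omega'$. Here $\Omega'$ is the set of weights of $W_{i,H}$ if $\gamma^t$ acts trivially on the diagram of $H$, and is the set in (F1) or (F2) otherwise. Thus $\Pi_{i,O}$ is $t$ times the convex hull of $\Omega'$, and its direction is $R_O$.

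We define two subspaces of $R$ using only the sets $\Omega_i$.
\begin{itemize}
\item Let $\Rfold$ be the sum, over all $i$ and all $\chi\in\Omega_i$, of the direction of the smallest face of $\Pi_i$ containing $\chi$.
\item If $Z=\Q$, there is a single index $i$, which we drop. Then $\Rss$ is the direction of $\Pi$. Let $\Rtri$ be the sum of the directions of the triangular faces of $\Pi$.
\end{itemize}

\begin{lemma}\label{lem:faces}
The space $\Rfold$ is the sum of the $R_O$ with $O$ folded. If $Z=\Q$, then $\Rtri$ is the sum of the $R_O$ for which $\Pi_O$ is not a cube.
\end{lemma}

\begin{proof}
Faces of a product are products of faces, so for $\Rfold$ we may treat each $O$ separately. If $O$ is not folded, all points of $\Omega_{i,O}$ are vertices, and $O$ contributes nothing. Suppose $O$ is folded, and choose $i$ such that it acts nontrivially on $W_i$. If $t\geq2$, every edge $[ta,tb]$ of $\Pi_{i,O}$ contains the weight $(t-1)a+b$ in its interior, and the edges span $R_O$. If $t=1$, we are in case (F1) or (F2). In (F1) the centre of every $2$-dimensional face is a weight. In (F2) the weight $0$ is an interior point. So a folded orbit contributes all of $R_O$.

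A $2$-dimensional face of a product is a parallelogram or comes from a single factor. The second claim therefore follows from section~\ref{sec:minuscule}.
\end{proof}

\subsection{Generic primes}\label{sec:generic}

Let $\frakp\mid p$ be a prime of good reduction, and let $\pi$ be the Frobenius endomorphism of the reduction. The group $\Gal_\Q$ acts on $\Lambda_\frakp\otimes\Q$.

\begin{lemma}\label{lem:kronecker}
If $\beta\in\Lambda_\frakp$ satisfies $\ord_p(\sigma\beta)=0$ for all $\sigma\in\Gal_\Q$, then $\beta$ is a root of unity. Hence $\ord_p$ does not vanish on any nonzero $\Gal_\Q$-stable subspace of $\Lambda_\frakp\otimes\Q$.
\end{lemma}

\begin{proof}
The number $\beta$ is a unit at all finite places. Its complex absolute values are all equal, so they are $1$ by the product formula. Apply Kronecker's theorem.
\end{proof}

The algebra $Z[\pi]$ is a product of number fields. For $i\colon Z\to\Q^{\al}$, let $\Omega_i(\frakp)$ be the image in $\Lambda_\frakp\otimes\Q$ of the set
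\begin{equation}\label{eq:eigen}
\{\lambda(\pi):\ \lambda\colon Z[\pi]\to\Q^{\al},\ \lambda|_Z=i\}.
\end{equation}
The group $\Gal_\Q$ permutes the sets $\Omega_i(\frakp)$.

Say that a semisimple element $s\in\gamma$ \defi{represents} $\frakp$ if, for every $i$, its set of eigenvalues on $W_i$ is \eqref{eq:eigen}. For example, if $\ell\neq p$ and $\Frob_\frakp$ maps to $\gamma$, then its image in $G$ represents $\frakp$. If $s$ represents $\frakp$ and $s^n\in S$, we have a surjection
\begin{equation}\label{eq:eval}
R\longrightarrow\Lambda_\frakp\otimes\Q,\qquad \chi\longmapsto\chi(s^n)\otimes\tfrac1n,
\end{equation}
which maps $\Omega_i$ onto $\Omega_i(\frakp)$.

The next lemma is Serre's theorem on maximal Frobenius tori, with the same proof, in an arbitrary component.

\begin{lemma}\label{lem:generic}
Outside a set of density $0$, the primes $\frakp$ with Frobenius $\gamma$ satisfy $\rk\Lambda_\frakp=\dim R$. In particular, $\dim R$ does not depend on $\ell$.
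\end{lemma}

\begin{proof}
Fix $\ell$ and put $d=\dim R$. We may restrict to good primes $\frakp\nmid\ell$ of degree one. By \eqref{eq:eval} we have $\rk\Lambda_\frakp\leq d$.

As $[L_\frakp:\Q]\leq(2g)!$, a fixed integer $m$ kills the torsion of every $\Lambda_\frakp$. Let $\alpha_1,\dots,\alpha_{2g}$ be the Frobenius eigenvalues. The Zariski closure of the group generated by $(\alpha_j^m)_j$ is then a subtorus $T_\frakp\leq\Gm^{2g}$ of dimension $\rk\Lambda_\frakp$. By Lemma~\ref{lem:kronecker}, a character $(a_j)_j$ is trivial on $T_\frakp$ if and only if $\sum_j a_j\ord_p(\sigma\alpha_j)=0$ for all $\sigma$. These valuations are rational numbers in $[0,1]$ with denominator at most $2g$. So only finitely many tori $T_\frakp$ occur.

Consider the set of $x\in\gamma$ such that the eigenvalues of $x^m$, in some order, lie in one of these tori of dimension less than $d$. It is Zariski closed. It is a proper subset of the irreducible variety $\gamma$, because the eigenvalues of $x^m$ for $x\in sS$ fill out a variety of dimension $d$. The union of its conjugates therefore meets the Galois image in a closed set of Haar measure $0$. The Chebotarev density theorem finishes the proof.
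\end{proof}

Call a good prime $\frakp\mid p$ \defi{$\gamma$-generic} if $K_\frakp=\Q_p$, if $\Frob_\frakp$ maps to $\gamma$ for a chosen place above $\frakp$, and if $\rk\Lambda_\frakp=\dim R$. There are infinitely many such primes. For them \eqref{eq:eval} is an isomorphism. Through it $\Gal_\Q$ acts on $R$ and permutes the sets $\Omega_i$, so it preserves $\Rfold$, and also $\Rss$ and $\Rtri$ when $Z=\Q$. Moreover, the space $R$ with its subsets $\Omega_i$ does not depend on $\ell$, up to isomorphism: to compare two values of $\ell$, use a $\gamma$-generic prime dividing neither.

\subsection{Slopes}

Let $\frakp\mid p$ be $\gamma$-generic, and now take $\ell=p$. The local representation $\rho\colon\Gal_{\Q_p}\to G_p(\Q_p)$ is crystalline. Its composite with $G_p\to\Phi_A$ is unramified, as one sees from another $\ell$, and has image $\langle\gamma\rangle$. The Hodge--Tate decomposition defines a cocharacter $\mu$ of $G^0$ over $\C_p$ with weights $0$ and $1$. The decomposition is stable under $\rho(\sigma)\otimes\sigma$, which says that
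\begin{equation}\label{eq:HT}
{}^\sigma\!\mu=\rho(\sigma)^{-1}\mu\,\rho(\sigma)\qquad\text{for all }\sigma\in\Gal_{\Q_p}.
\end{equation}
Call an orbit $O$ \defi{active} if $\mu_H$ is nontrivial for some $H\in O$.

\begin{proposition}\label{prop:slopes}
There is an element $s\in\gamma\subset G_p(\Q_p^{\al})$ that represents $\frakp$. For the resulting action of $\Gal_\Q$ on $R$, every nonzero stable subspace that is a sum of spaces $R_O$ contains $R_O$ for some active $O$.
\end{proposition}

\begin{proof}
Fontaine's functor $D_{\textup{cris}}$ \cite{Fontaine}, composed with $\rho$, is a fibre functor on the representations of $G_p$. Since the residue field is $\mathbb{F}_p$, the crystalline Frobenius $\varphi$ is a linear tensor automorphism of it. Over $\Q_p^{\al}$ we identify this functor with the forgetful one, and let $s\in G_p(\Q_p^{\al})$ correspond to $\varphi^{-1}$.

On an unramified representation $\varphi^{-1}$ acts as the arithmetic Frobenius, so $s\in\gamma$. The space $D_{\textup{cris}}(V_p(A))$ is dual to the first crystalline cohomology of the reduction, compatibly with endomorphisms. On it $\varphi^{-1}$ acts as $\pi$, and $Z[\pi]\otimes\Q_p$ acts faithfully. So $s$ is semisimple and represents $\frakp$.

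Let $\mathfrak n$ be the sum of the simple ideals of $\operatorname{Lie}G^0$ that belong to inactive orbits. These are the simple ideals centralised by all $\rho(\sigma)^{-1}\mu\rho(\sigma)$. By \eqref{eq:HT}, they are also those centralised by all ${}^\sigma\!\mu$. Hence $\mathfrak n$ is defined over $\Q_p$ and stable under $\rho$. It is a crystalline representation whose Hodge--Tate weights are all $0$. By weak admissibility, the eigenvalues of $\varphi$ on $D_{\textup{cris}}(\mathfrak n)$ are $p$-adic units.

It follows that $\ord_p\alpha(s^n)=0$ for every root $\alpha$ of $\mathfrak n$. The restrictions of these roots to $S$ span the sum of the $R_O$ with $O$ inactive. So under \eqref{eq:eval} the valuation $\ord_p$ vanishes on this sum. By Lemma~\ref{lem:kronecker}, the sum contains no nonzero stable subspace.
\end{proof}

\section{The connected monodromy field}\label{sec:bounds}

\subsection{Upper bounds}

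\begin{proof}[Proof of Theorem~\textup{\ref{thm:field}(b)}]
For each prime number $p$ not below $\frakp$, a power of $\Frob_\frakp$ generates a Zariski dense subgroup of a torus in $G_p^0$. This torus has dimension $\rk\Lambda_\frakp$, so it is maximal. It is split whenever $L=L_\frakp$ embeds in $\Q_p$.

Replace $K$ by $\KEnd L$, which does not change the groups $G_p^0$. Let $\gamma\in\Phi_A$, and choose a $\gamma$-generic prime $\frakq$ of the new field whose residue characteristic $p$ differs from that of $\frakp$. Then $L\subseteq K_\frakq=\Q_p$, so $G_p^0$ is split. Hence $\Gal_{\Q_p}$ fixes every conjugacy class of cocharacters of $G_p^0$. By \eqref{eq:HT}, $\gamma$ fixes the class $[\mu]$ of the Hodge--Tate cocharacter at $\frakq$.

By Lemma~\ref{lem:rigid}(b), no active orbit is folded. But $\Rfold$ is stable under $\Gal_\Q$, and by Lemma~\ref{lem:faces} it is the sum of the $R_O$ with $O$ folded. Proposition~\ref{prop:slopes} gives $\Rfold=0$. This condition does not depend on $\ell$. So, for a fixed $\ell$, every $\gamma$ acts trivially on the Dynkin diagram of $G_\ell^0$. We conclude by Lemma~\ref{lem:inner}.
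\end{proof}

\subsection{Lower bounds and the reflex field}\label{sec:reflex}

We use Deligne's theorem that Hodge classes on abelian varieties are absolute Hodge \cite[Theorem 2.11]{Del82} in the following form.

Let $A$ be a complex abelian variety, with $V=H_1(A,\Q)$ and Hodge cocharacter $\mu$. Let $M\leq\GL_V$ be a connected reductive group containing $\MT(A)$. It contains the homotheties, so it is the stabiliser of its invariant tensors $t$ in the spaces $(V\otimes V^\vee)^{\otimes n}$. For $\sigma\in\Aut(\C)$, put $V'=H_1(\sigma A,\Q)$, with Hodge cocharacter $\mu'$. By Deligne's theorem, each $t$ has a conjugate ${}^\sigma t$, which is a rational Hodge tensor on $V'$. Let $M'\leq\GL_{V'}$ be the stabiliser of these conjugates. Let $\calP_\sigma$ be the $\Q$-scheme of isomorphisms $V\to V'$ taking every $t$ to ${}^\sigma t$.

\begin{lemma}\label{lem:conjugation}
The scheme $\calP_\sigma$ is a right $M$-torsor. The isomorphism of adelic Tate modules induced by $\sigma$ lies in $\calP_\sigma(\A_f)$. Conjugation by any $x\in\calP_\sigma(\C)$ takes the class ${}^\sigma[\mu]$ of $M_\C$ to the class $[\mu']$ of $M'_\C$.
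\end{lemma}

\begin{proof}
The second assertion is the \'etale part of the definition of ${}^\sigma t$. It shows that $\calP_\sigma$ is nonempty, hence a torsor. On de Rham homology, $\sigma$ induces a semilinear isomorphism $V_\C\to V'_\C$ that takes $t$ to ${}^\sigma t$ and respects the Hodge filtrations. Write it as $x\circ(1\otimes\sigma)$. Then $x\in\calP_\sigma(\C)$. The cocharacters $x\,{}^\sigma\!\mu\,x^{-1}$ and $\mu'$ of $M'_\C$ split the same filtration, so they are conjugate in $M'(\C)$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:field}(a)} and \textup{(c)}]
Take $M=\MT(A)$ and $\sigma\in\Aut(\C\,|\,K)$. Then $V'=V$, and $M'=M$ because $\sigma$ permutes the Hodge tensors. So $\calP_\sigma$ defines an outer automorphism $\theta_\sigma$ of $M$. This outer automorphism is defined over $\Q$, it is induced by the action of $\sigma$ on $V_\ell(A)$, and it satisfies
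\[
\theta_\sigma({}^\sigma[\mu])=[\mu].
\]
If $\sigma$ fixes $\Kconn$, it acts on $V_\ell(A)$ through $G_\ell^0\leq M_{\Q_\ell}$. Then $\theta_\sigma$ is trivial, and $\sigma$ fixes $[\mu]$. This proves (a).

For (c), let $\sigma$ fix $\KEnd E$. Then $\theta_\sigma$ fixes $[\mu]$ and the class of each irreducible constituent of $V_\C$. By Lemma~\ref{lem:rigid}(b), it acts trivially on the diagram of each factor $H$ with $\mu_H$ nontrivial. Every factor of $M$ is Galois conjugate to such an $H$, by the minimality of the Mumford--Tate group. As $\theta_\sigma$ commutes with $\Gal_\Q$, it acts trivially on the whole diagram. If $G_\ell^0=M_{\Q_\ell}$, then Lemma~\ref{lem:inner} applies over $\KEnd E$ and gives (c).
\end{proof}

This proof of (a) and (c) works over any finitely generated field $K\subset\C$.

\subsection{The case of centre $\Q$}

In this subsection $Z=\Q$ and $K=\KEnd$, so $\Phi_A=\Psi_A$. There is a single representation $W=\bigotimes_HW_H$, and every $W_H$ is nontrivial. There is at least one factor, since a Hodge--Tate cocharacter is not scalar.

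\begin{proposition}\label{prop:free}
Let $\gamma\in\Phi_A$, and let $\ell$ be any prime.
\begin{enumerate}
\item[(a)] If $\gamma\neq1$, then every orbit $O$ of $\langle\gamma\rangle$ is folded.
\item[(b)] Either all the polytopes $\Pi_O$ are cubes, or none is. In the second case they are all affinely isomorphic.
\end{enumerate}
\end{proposition}

\begin{proof}
First take $\ell=p$, where $\frakp\mid p$ is $\gamma$-generic. By Lemma~\ref{lem:rigid}(a), only one orbit is active. By Proposition~\ref{prop:slopes}, we therefore cannot partition the orbits into two nonempty sets such that both of the corresponding sums of spaces $R_O$ are stable under $\Gal_\Q$.

The covariance of the uniform measure on $\Omega$ defines a Euclidean structure on $\Rss$. It is invariant under $\Gal_\Q$, and the $R_O$ are mutually orthogonal because $\Omega$ is a product. So if a sum of spaces $R_O$ is stable, the complementary sum is stable too. Thus the only stable sums are $0$ and $\Rss$. In particular, each of $\Rfold$ and $\Rtri$ is $0$ or $\Rss$.

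Suppose $\Rtri=\Rss$. Consider the equivalence relation on the edges of $\Pi$ generated by being parallel and by lying in a common triangular face. Any two edges of a polytope are joined by a chain of $2$-dimensional faces in which neighbours share an edge. Hence the equivalence classes correspond to the orbits $O$, and the edges in a class span $R_O$. So the decomposition $\Pi=\{c\}\times\prod_O\Pi_O$ is determined by $\Omega$. The group $\Gal_\Q$ permutes its factors, and does so transitively by the previous paragraph.

These conclusions depend only on $(R,\Omega)$, so they hold for every $\ell$. With Lemma~\ref{lem:faces} they give (b). They also show that either every orbit is folded or none is. If none is, then $\gamma=1$ by Lemma~\ref{lem:inner}.
\end{proof}

\begin{corollary}\label{cor:stabiliser}
The stabiliser in $\Phi_A$ of a factor $H$ has order at most $2$. If it has order $2$, then its generator acts nontrivially on the diagram of $H$, and $(H,W_H)$ is as in \textup{(F1)} or \textup{(F2)}. Moreover, $\dim W\geq2^{\#\Phi_A}$.
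\end{corollary}

\begin{proof}
By Proposition~\ref{prop:free}(a), the stabiliser acts faithfully on the diagram of $H$. It fixes the highest weight of $W_H$, which gives the first two claims. If the stabiliser is trivial, the orbit of $H$ contributes $\#\Phi_A$ tensor factors of dimension at least $2$. Otherwise it contributes $\#\Phi_A/2$ tensor factors of dimension at least $6$.
\end{proof}

\begin{corollary}\label{cor:necessary}
If $\End A^{\al}=\Z$, then $\Phi_A$ and $g$ satisfy \textup{(i)} or \textup{(ii)} of Theorem~\textup{\ref{thm:EndZ}}.
\end{corollary}

\begin{proof}
Here $W$ is symplectic of dimension $2g$. So every $W_H$ is self-dual, and an odd number of them are symplectic. Hence some $H$ with $W_H$ symplectic has a $\Phi_A$-orbit of odd size $n$.

Suppose the stabiliser of $H$ is trivial. Then $\#\Phi_A=n$ is odd, so all stabilisers are trivial by Corollary~\ref{cor:stabiliser}. Every orbit has size $n$, and $2g$ is an $n$th power. This is (i).

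Otherwise the stabiliser is generated by an involution $c$. Since $W_H$ is symplectic, $H$ has type $A_{2k-1}$ and $W_H=\bigwedge^k$, with $k\geq3$ odd. Apply Proposition~\ref{prop:free}(b) to $\gamma=c$. The polytope of the orbit $\{H\}$ is a cube, by (F1), so every $\Pi_O$ is a cube. If $c$ moved some $\Phi_A$-conjugate of $H$, the polytope of that orbit would be a dilated hypersimplex of dimension $2k-1$, which is not a cube. So $c$ stabilises every conjugate of $H$, and therefore equals each of its own conjugates. Thus $c$ is central, and $\langle c\rangle$ has odd index $n$. By the Schur--Zassenhaus theorem, $\Phi_A=\Phi'\times\langle c\rangle$ with $\#\Phi'=n$.

Now apply Proposition~\ref{prop:free}(b) to $\gamma=1$. The weight polytope of $W_H$ is not a cube. So the weight polytope of every factor has dimension $2k-1$ and $\binom{2k}{k}$ vertices. In the table of section~\ref{sec:minuscule}, only $(A_{2k-1},\bigwedge^k)$ has these invariants, as $\binom{2k}{k}$ exceeds $4k-2$ and is not a power of $2$. If there are $r$ factors, then $2g=\binom{2k}{k}^r$, and $r$ is odd because $W$ is symplectic. Finally, $\Phi'$ permutes the factors freely, so $n\mid r$. This is (ii).
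\end{proof}

\section{Descent below the reflex field}\label{sec:descent}

\subsection{Setup}

\begin{setup}\label{setup}
Let $F\subset\R$ be a totally real field of degree $r$, and call the given real place $\tau_1$. Let $\widetilde H$ be one of the following groups of unitary similitudes over $F$.
\begin{enumerate}
\item[(C)] The group of the form $\sum_j\bar x_jx_j$ on $D^m$, where $m\geq1$ and $D$ is a quaternion algebra over $F$ that is split at $\tau_1$ and ramified at the other real places. Put $E=F$, and let $W$ be the standard representation, of dimension $2m$.
\item[(A)] The group of a Hermitian form of rank $2k$, with $k\geq3$ odd, over a CM quadratic extension $E\subset\C$ of $F$. The form has signature $(2k-1,1)$ at $\tau_1$ and is definite at the other real places. Let $W=\bigwedge^k$.
\end{enumerate}
Put $\widetilde J=\Res_{F|\Q}\widetilde H$, and let $J$ be its adjoint group. Let $(\widetilde J,\widetilde X)$ be the Shimura datum that is trivial at the real places other than $\tau_1$, and that at $\tau_1$ is the Siegel datum in case (C) and is given by $z\mapsto\operatorname{diag}(z,\dots,z,\bar z)$ in case (A). Let $(J,X)$ be the adjoint datum. Both have reflex field $E$.
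\end{setup}

The representation $\bigotimes_{\tau\colon F\to\C}W_\tau$ of the simply connected cover of $J_\C$ is self-dual, and its highest weight is fixed by all diagram automorphisms. By Tits \cite{Tits}, there is a unique irreducible representation $V$ over $\Q$ whose complexification is a multiple of it. The commutant $B$ of $V$ is $\Q$ or a quaternion algebra over $\Q$. It splits at every place where $J$ is quasi-split. In case (C) its Brauer class is the corestriction of that of $D$.

Let $M\leq\GL_V$ be generated by the image of the simply connected group and by the homotheties, so that $M/\Gm=J$. The Hodge cocharacter of a point of $X$ has weights $\pm\frac12$ on $W_{\tau_1}$ and is trivial on the other tensor factors. So the point lifts uniquely to a homomorphism from the Deligne torus to $M_\R$ that gives $V$ a Hodge structure of type $\{(-1,0),(0,-1)\}$. These Hodge structures are polarisable \cite[1.1.18]{Del79}, and $(M,X)$ is a Shimura datum of Hodge type with reflex field $E$. Since $J$ is simple over $\Q$, the generic Mumford--Tate group on $X$ is $M$.

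Let $N$ be the normaliser of $M$ in the group of $B$-linear automorphisms of $V$. Then $N/\Gm=\Aut(J)$, and $N/M$ is the automorphism group scheme of the Dynkin diagram. The rational points of $N/M$ form the group $\Aut(E)$. The Galois orbit of the class $[\mu]$ of Hodge cocharacters is identified with $\Hom(E,\C)$, and $\Aut(E)$ acts on it by precomposition. In particular, this action is free.

Fix a subgroup $\Gamma\leq\Aut(E)$. For $\gamma\in\Gamma$, let $N_\gamma$ be the corresponding component of $N$. Put
\[
\calN=\bigsqcup_{\gamma\in\Gamma}N_\gamma(\A_f),
\]
a group with a homomorphism to $\Gamma$ whose kernel is $M(\A_f)$.

\subsection{The descent}

\begin{proposition}\label{prop:descent}
Suppose there is a compact open subgroup $U'\leq\calN$ that maps onto $\Gamma$ and such that, for $U=U'\cap M(\A_f)$, the canonical model $Y=\Sh_U(M,X)$ is connected as a scheme over $E$. Then there is an abelian variety $A$ of dimension $\frac12\dim V$ over a number field such that:
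\begin{itemize}
\item its geometric endomorphism algebra is $B$, and is defined over the ground field;
\item it satisfies the Mumford--Tate conjecture; and
\item $\Phi_A=\Psi_A\simeq\Gamma$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the complex points of $Y$.} Consider triples $(A,\iota,\eta)$ consisting of a complex abelian variety up to isogeny, an action $\iota$ of $B$, and a $B$-linear isomorphism $\eta$ from $V\otimes\A_f$ to the adelic Tate module of $A$. Call a triple \defi{admissible} if there is a $B$-linear isomorphism $\beta\colon V\to H_1(A,\Q)$ such that the Hodge structure pulled back by $\beta$ lies in $X$ and $\beta^{-1}\eta\in\calN$.

Two choices of $\beta$ differ by a rational point of some $N_\gamma$ that fixes $[\mu]$. This forces $\gamma=1$, so they differ by an element of $M(\Q)$. Since $\calN=M(\A_f)U'$, the isomorphism classes of admissible triples, with $\eta$ taken modulo $U'$, form the set
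\[
M(\Q)\backslash X\times\calN/U'=M(\Q)\backslash X\times M(\A_f)/U=Y(\C).
\]
By the moduli description of canonical models of Hodge type \cite[\S14]{Milne}, the action of $\Aut(\C\,|\,E)$ on $Y(\C)$ is given by conjugation of triples.

\emph{Step 2: the action extends to $\Aut(\C\,|\,E^\Gamma)$.} Let $\sigma\in\Aut(\C\,|\,E^\Gamma)$, and let $(A,\iota,\eta)$ be admissible. We show that its conjugate by $\sigma$ is admissible. Identify $H_1(A,\Q)$ with $V$ through $\beta$, and let $h\in X$ be the Hodge structure. We use the notation of Lemma~\ref{lem:conjugation}. Write $h'$ for the Hodge structure on $V'$, and put $J'=M'/\Gm$.

There is $\gamma\in\Gamma$ with $\gamma[\mu]={}^\sigma[\mu]$. The scheme $\calQ=\calP_\sigma N_\gamma$ is a right $M$-torsor over $\Q$. It consists of $B$-linear isomorphisms $V\to V'$, and by Lemma~\ref{lem:conjugation} these take $M$ to $M'$ and $[\mu]$ to $[\mu']$. It has a point over $\A_f$, since both $\calP_\sigma$ and $N_\gamma$ do.

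We claim that $\calQ$ has a real point taking $h$ to $h'$. The group $M'$ contains the image of $h'$ and preserves a polarisation of $\sigma A$ up to scalars. So conjugation by $h'(i)$ is a Cartan involution of $J'_\R$, just as conjugation by $h(i)$ is one of $J_\R$. Twisting by these involutions gives two compact adjoint groups, which still receive $h$ and $h'$. The isomorphism of Dynkin diagrams defined by $\calQ$ comes from an isomorphism of these compact groups. It matches $[\mu]$ with $[\mu']$, so after a conjugation it takes $h$ to $h'$. Twisting back, we obtain a real point of $\calQ/\Gm$ taking $h$ to $h'$ in the adjoint groups. This point lifts to $\calQ(\R)$ by Hilbert's Theorem~90. The lift takes $h$ to $h'$, because both have weight $-1$. The claim follows.

Thus $\calQ$ has points over all completions of $\Q$. The Hasse principle holds for torsors under adjoint groups \cite[Theorem 6.22]{PR}. So $\calQ/\Gm$ has a rational point, which lifts to some $\beta'\in\calQ(\Q)$. It differs from the real point just found by an element of $M(\R)$, so it pulls $h'$ back to a point of $X$. Also $\beta'^{-1}\circ\sigma\circ\eta\in N_{\gamma^{-1}}(\A_f)\,\eta\subseteq\calN$. Hence the conjugate triple is admissible.

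\emph{Step 3: the stabiliser of a generic point.} The scheme $Y$ is normal and connected, so it is integral. The group $\Aut(\C\,|\,E)$ therefore acts transitively on the complex points lying over its generic point. Let $y$ be such a point, and let $K_1=E(y)\subset\C$. For $\sigma\in\Aut(\C\,|\,E^\Gamma)$, the stabiliser of $\sigma y$ in $\Aut(\C\,|\,E)$ is $\Aut(\C\,|\,\sigma K_1)$. So $E(\sigma y)=\sigma K_1$ has transcendence degree $\dim Y$, and $\sigma y$ also lies over the generic point.

It follows that the stabiliser $\Sigma$ of $y$ in $\Aut(\C\,|\,E^\Gamma)$ maps onto $\Gal(E\,|\,E^\Gamma)$, with kernel $\Aut(\C\,|\,K_1)$. Thus $\Sigma$ acts on $K_1$ through a finite group. The fixed field $K_0=K_1^\Sigma$ is finitely generated, and
\[
\Sigma=\Aut(\C\,|\,K_0),\qquad K_0\cap E=E^\Gamma .
\]

\emph{Step 4: a model.} Choose a $U'$-stable $\widehat\Z$-lattice in $V\otimes\A_f$. It singles out an abelian variety $A_y$ in the isogeny class given by $y$, with an action $\iota$ of an order of $B$. The pair $(A_y,\iota)$ is defined over $K_0^{\al}$, and by Step~3 it is isomorphic to all its conjugates over $K_0$.

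Special subvarieties of $Y$ are defined over $\Q^{\al}$, so $y$ is Hodge generic. Hence $\MT(A_y)=M$, the endomorphism algebra is $B$, and $\Aut(A_y,\iota)=\{\pm1\}$. The obstruction to descending the pair to $K_0$ is therefore a class in $H^2(K_0,\{\pm1\})=\operatorname{Br}(K_0)[2]$. It vanishes over the function field $K$ of a corresponding Severi--Brauer variety. So the pair has a model $(A,\iota)$ over $K$. Embed $K$ in $\C$ over $K_0$. Since $K_0$ is algebraically closed in $K$, we still have $K\cap E=E^\Gamma$.

\emph{Step 5: monodromy and specialisation.} As $y$ is generic, the $\ell$-adic Galois image of $A$ contains a finite index subgroup of the geometric monodromy group of a component of $Y$ at neat level. This is an arithmetic subgroup of $M^{\textup{der}}$, and it is Zariski dense in $M^{\textup{der}}$ by the Borel density theorem. The determinant has infinite image, so $G_\ell^0=M_{\Q_\ell}$. By section~\ref{sec:reflex}, $\Kconn=KE$. Hence $\pi_0(G_\ell)\simeq\Gal(KE\,|\,K)\simeq\Gamma$.

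Spread $(A,\iota)$ out over a variety with function field $K$. By Serre's form of the Hilbert irreducibility theorem (see \cite[\S1]{Noot}), some closed fibre has the same $\ell$-adic Galois image as $A$. This fibre is defined over a number field and has the same group $G_\ell$. By Faltings's theorem its geometric endomorphism algebra is still $B$. Its Mumford--Tate group has dimension at most $\dim M=\dim G_\ell^0$, so it satisfies the Mumford--Tate conjecture.
\end{proof}

\subsection{Connected components}

In case (A), an element of $J(\A_f)$ has a multiplier in $\A_{F,f}^\times$, well defined modulo norms from $E$. Let $\omega\colon J(\A_f)\to\{\pm1\}$ be the composite of the multiplier with the quadratic character of $E\,|\,F$.

\begin{lemma}\label{lem:connected}
Let $U\leq M(\A_f)$ be a compact open subgroup containing the scalars $\widehat\Z^\times$. In case \textup{(A)}, suppose also that $\omega$ is nontrivial on $U$. Then $\Sh_U(M,X)$ is connected over $E$.
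\end{lemma}

\begin{proof}
The kernels of $M\to J$ and $\widetilde J\to J$ are induced tori, so both maps are surjective on rational, real and adelic points. Since $\A_f^\times=\Q^\times\widehat\Z^\times$, the variety $Y=\Sh_U(M,X)$ equals the Shimura variety of $(J,X)$ whose level is the image of $U$. So $\Sh(\widetilde J,\widetilde X)$ maps onto $Y$ over $E$. This map is invariant under the preimage $\widetilde U\leq\widetilde J(\A_f)$ of the image of $U$, and $\widetilde U$ contains the centre.

The derived group of $\widetilde J$ is simply connected. Let $T$ be the quotient torus. Then $T(\A_f)$ acts transitively on the geometric components of $\Sh(\widetilde J,\widetilde X)$. The rational points in the identity component of $T(\R)$ act trivially, and $\Gal_E$ acts through the reflex norm $\A_{E,f}^\times\to T(\A_f)$ \cite[Theorem 5.17 and \S13]{Milne}.

In case (C), the multiplier identifies $T$ with $\Res_{F|\Q}\Gm$, and the reflex norm is the identity. So $\Gal_E$ acts transitively on the components.

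In case (A), let $\nu$ be the multiplier. The pair $(\nu,\det/\nu^k)$ identifies $T$ with $\Res_{F|\Q}(\Gm\times\mathrm U_1)$. The reflex norm and the centre map to $T(\A_f)$ by
\[
e\longmapsto\bigl(e\bar e,(e/\bar e)^{k-1}\bigr),\qquad e\longmapsto\bigl(e\bar e,(e/\bar e)^{k}\bigr).
\]
By Hilbert's Theorem~90, their images generate $\Nm(\A_{E,f}^\times)\times\mathrm U_1(\A_{F,f})$. By class field theory, the quotient of $\A_{F,f}^\times$ by the norms and the totally positive elements of $F$ has order $2$, and it is detected by the quadratic character of $E\,|\,F$. By hypothesis $\widetilde U$ maps onto this quotient. So $\Gal_E$ acts transitively on the geometric components of $Y$.
\end{proof}

\begin{lemma}\label{lem:quasisplit}
Suppose that $J$ is quasi-split at every finite prime. In case \textup{(A)}, suppose also that $E\,|\,F$ ramifies at some finite prime. Then $B=\Q$, and the hypothesis of Proposition~\textup{\ref{prop:descent}} holds for every $\Gamma\leq\Aut(E)$.
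\end{lemma}

\begin{proof}
The algebra $B$ splits at all finite primes, so $B=\Q$. Let $J_0$ be the quasi-split inner form of $J$, and define $V_0$, $M_0$ and $N_0$ from it as before. The isomorphisms $V_0\to V$ that induce the inner twisting form a torsor under the connected group $M_0$. It has points over every $\Q_p$, and hence over $\A_f$ by Lang's theorem. We use such a point to identify $N(\A_f)$ with $N_0(\A_f)$.

Choose a pinning of $J_0$ over $\Q$, with maximal torus $T_0\leq M_0$. The group $\Gamma$ acts on $J_0$ by pinned automorphisms. This action lifts uniquely to a homomorphism $\Gamma\to N_0(\Q)$ fixing a highest weight vector. Let $T_0^c$ be the maximal compact subgroup of $T_0(\A_f)$. It contains $\widehat\Z^\times$ and is normalised by $\Gamma$. The compact group $T_0^c\Gamma$ stabilises a lattice in $V\otimes\A_f$. Let $U'$ be the stabiliser of this lattice in $\calN$. It is compact and open, and it maps onto $\Gamma$.

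In case (C), Lemma~\ref{lem:connected} finishes the proof. In case (A), consider the similitudes $\operatorname{diag}(1_k,u1_k)$ of the hyperbolic Hermitian space, which have multiplier $u$. They define a homomorphism $\Res_{F|\Q}\Gm\to T_0/\Gm$. It lifts to $T_0$, because every extension of an induced torus by $\Gm$ splits. At a ramified prime of $E\,|\,F$, take for $u$ a local unit that is not a norm. We obtain an element of $T_0^c$ on which $\omega=-1$, and Lemma~\ref{lem:connected} applies again.
\end{proof}

\section{Proof of main results and final remarks}\label{sec:proof}

Theorem~\ref{thm:field} was proved in section~\ref{sec:bounds}.

\subsection{Trivial endomorphism ring}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:EndZ}}]
Necessity is Corollary~\ref{cor:necessary}. For the converse, recall that a group of odd order is solvable, by Feit--Thompson. By Shafarevich's theorem \cite[Theorem 9.6.1]{NSW} it is the Galois group of an extension of $\Q$. This extension has odd degree, so it is totally real.

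In case (i), write $2g=(2m)^n$, and let $F\,|\,\Q$ be Galois with group $\Phi$. As $n-1$ is even, there is a quaternion algebra $D$ over $F$ ramified exactly at the real places other than $\tau_1$. Use case (C) of Setup~\ref{setup}, with $\Gamma=\Phi$.

In case (ii), let $F\,|\,\Q$ be Galois with group $\Phi'\times\Z/(r/n)\Z$, and let $E=F(\sqrt{-1})$. Since $r$ is odd, $E\,|\,F$ ramifies above $2$. We want a Hermitian form of rank $2k$ that is hyperbolic at every finite prime, has signature $(2k-1,1)$ at $\tau_1$, and is definite at the other real places. As $k$ is odd, the discriminant $(-1)^k\det$ of these local forms fails to be a norm exactly at the $r-1$ definite places. This number is even, so the form exists by Landherr's theorem. Use case (A) of Setup~\ref{setup}, with $\Gamma=\Phi'\times\Gal(E\,|\,F)\simeq\Phi$.

In both cases $J$ is quasi-split at all finite primes. By Lemma~\ref{lem:quasisplit} we have $B=\Q$, so $\dim V=2g$, and Proposition~\ref{prop:descent} provides the required abelian variety.
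\end{proof}

\subsection{Definite quaternionic multiplication}

When $[F:\Q]$ is even, the algebra $D$ in case (C) must ramify at an odd number of finite primes. We need this set of primes to be stable under $\Gamma$.

\begin{lemma}\label{lem:field}
Every finite group $\Gamma$ acts faithfully on a totally real number field $F$ in such a way that some finite prime of $F$ has an orbit of odd size.
\end{lemma}

\begin{proof}
Let $P$ be a Sylow $2$-subgroup of $\Gamma$, and let $e=\#\Gamma$. For a $2$-adic field of degree $d$ containing $\sqrt{-1}$, the maximal pro-$2$ quotient of the absolute Galois group is a Demushkin group on $d+2$ generators \cite[Theorems 3.9.11 and 7.5.11]{NSW}. It has a free quotient of rank $d/2+1$. So there is a Galois extension $\mathcal L\,|\,\mathcal K$ of $2$-adic fields with group $P$. By weak approximation and Krasner's lemma, $\mathcal K$ is the completion of a totally real field $F_0$ at a prime $w$.

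By Hilbert irreducibility with weak approximation, there is a polynomial of degree $e$ over $F_0$ with Galois group $S_e$ that splits at every real place and defines the algebra $\mathcal L^{e/\#P}$ at $w$. Its splitting field $F$ is totally real. Embed $\Gamma$ in $S_e$ by the regular representation. A decomposition group at $w$ is a copy of $P$ acting freely on the roots, so it is conjugate in $S_e$ to $P\leq\Gamma$. Thus some prime of $F$ has stabiliser $P$ in $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:typeIII}}]
Part (b) follows from Corollary~\ref{cor:stabiliser}, since $\dim W\leq2g$, and $\dim W=g$ when $B$ is a quaternion algebra.

For (a), note that extending the ground field inside $\Kconn$ replaces $\Psi_A$ by any given subgroup. It therefore suffices to realise the alternating groups $\Gamma$ of degree at least $5$. These are perfect and have even order.

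Take $F$ as in Lemma~\ref{lem:field}, so that $r=[F:\Q]$ is even. Let $D$ be ramified exactly at the $r-1$ real places other than $\tau_1$ and at one $\Gamma$-orbit of finite primes of odd size. Use case (C) of Setup~\ref{setup} with $m=1$. The corestriction of $D$ has invariant $(r-1)/2$ at infinity, so $B$ is a definite quaternion algebra.

Let $\widehat{\mathcal O}$ be a maximal order of $D\otimes\A_f$. Let $C\leq\Aut(J)(\A_f)$ be the compact group of automorphisms of the ring $\widehat{\mathcal O}$ that act on its centre through an element of $\Gamma$. The finite ramification of $D$ is stable under $\Gamma$, so $C$ maps onto $\Gamma$. The preimage $\widetilde C$ of $C$ in $\calN$ is open, and it is an extension of $C$ by $\A_f^\times$. Let $U'$ be the kernel of
\[
\det\colon\widetilde C\longrightarrow\A_f^\times/\widehat\Z^\times .
\]
Then $U'$ is open. It is an extension of an open subgroup of $C$ by $\widehat\Z^\times$, so it is compact. It contains all commutators in $\widetilde C$, so it maps onto the perfect group $\Gamma$. By Lemma~\ref{lem:connected}, Proposition~\ref{prop:descent} applies. It gives an abelian variety of dimension $2^r$ with all the required properties.
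\end{proof}

\subsection{Examples}

\begin{example}
Let $B$ be a definite quaternion algebra over $\Q$, and let $A$ be fully of Lefschetz type in the sense of \cite[\S2.2]{CLV}, of dimension $g=2m$. This includes the Mumford--Tate conjecture for $A$. The polarisation is given by a skew-Hermitian matrix $T\in\mathrm M_m(B)$, and the Hodge group is a form of $\mathrm{SO}_{2m}$ of discriminant $\delta=(-1)^m\nrd(T)$. The group $\Gal_\Q$ acts on its Dynkin diagram through the quadratic character of $\delta$. The Hodge cocharacter is a half-spin coweight, so it is moved by the diagram involution. Hence $E=\Q(\sqrt\delta)$, and Theorem~\ref{thm:field} gives
\[
\Kconn=\KEnd(\sqrt\delta).
\]

For the genus $4$ family of \cite{CLV} one has $\nrd(T)=1/8$ \cite[\S7.1]{CLV}. We recover $\Q(\varepsilon_A)=\Q(i,\sqrt2)=\Q(\zeta_8)$, and we see why this field does not vary with the parameter. The upper bound in \eqref{eq:sandwich} can be observed as well. The reduced Frobenius polynomial at $41$ computed in \cite[\S4.1]{CLV} is $x^4-2x^3-30x^2-82x+41^2$. Its roots $\alpha_1,\bar\alpha_1,\alpha_2,\bar\alpha_2$ satisfy $(\alpha_1-\bar\alpha_1)^2(\alpha_2-\bar\alpha_2)^2=2^{11}$, so $\sqrt2\in L_{41}$.
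\end{example}

\begin{example}\label{ex:BHPS}
For a fourfold with $\End A^{\al}=\Z$, Theorem~\ref{thm:EndZ} says that $\Phi_A$ has order $1$ or $3$. The two families of Jacobians over $\Q$ in \cite{BHPS} are of Mumford type, with reflex fields $\Q(\zeta_7)^+$ and $\Q(\zeta_9)^+$. By Theorem~\ref{thm:field}(a), every rational fibre without extra endomorphisms has the corresponding cubic field as its connected monodromy field.
\end{example}

\begin{thebibliography}{BHPS}

\bibitem[BC]{BC} G.~Banaszak and V.~Cantoral-Farf\'an, \emph{A remark on the component group of the Sato--Tate group}, preprint, 2022.

\bibitem[BK]{BK} G.~Banaszak and K.~S. Kedlaya, \emph{An algebraic Sato--Tate group and Sato--Tate conjecture}, Indiana Univ. Math. J. \textbf{64} (2015), 245--274.

\bibitem[Bog]{Bogomolov} F.~A. Bogomolov, \emph{Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques}, C. R. Acad. Sci. Paris \textbf{290} (1980), 701--703.

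\bibitem[BHPS]{BHPS} T.~Bouchet, J.~Hanselman, A.~Pieper, and S.~Schiavone, \emph{Mumford-type Shimura curves contained in the Torelli locus}, arXiv:2510.00093.

\bibitem[CLV]{CLV} V.~Cantoral-Farf\'an, D.~Lombardo, and J.~Voight, \emph{Monodromy groups of Jacobians with definite quaternionic multiplication}, arXiv:2303.00804; to appear in Proc. London Math. Soc.

\bibitem[CoLV]{CoLV} E.~Costa, D.~Lombardo, and J.~Voight, \emph{Identifying central endomorphisms of an abelian variety via Frobenius endomorphisms}, Res. Number Theory \textbf{7} (2021).

\bibitem[De1]{Del79} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. \textbf{33}, part 2, 1979, 247--289.

\bibitem[De2]{Del82} P.~Deligne, \emph{Hodge cycles on abelian varieties}, Lecture Notes in Math. \textbf{900}, Springer, 1982, 9--100.

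\bibitem[DN]{DN} K.~Doi and H.~Naganuma, \emph{On the algebraic curves uniformized by arithmetical automorphic functions}, Ann. of Math. \textbf{86} (1967), 449--460.

\bibitem[Fal]{Faltings} G.~Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. \textbf{73} (1983), 349--366.

\bibitem[Fon]{Fontaine} J.-M. Fontaine, \emph{Repr\'esentations $p$-adiques semi-stables}, Ast\'erisque \textbf{223} (1994), 113--184.

\bibitem[GGL]{GGL} A.~Gallese, H.~Goodson, and D.~Lombardo, \emph{Monodromy groups and exceptional Hodge classes, I: Fermat Jacobians}, arXiv:2405.20394.

\bibitem[GL]{GL} A.~Gallese and D.~Lombardo, \emph{Connected monodromy fields of Jacobians with complex multiplication}, arXiv:2510.21247.

\bibitem[Mil]{Milne} J.~S. Milne, \emph{Introduction to Shimura varieties}, Clay Math. Proc. \textbf{4}, 2005, 265--378.

\bibitem[MS]{MS} J.~S. Milne and K.-y. Shih, \emph{Conjugates of Shimura varieties}, Lecture Notes in Math. \textbf{900}, Springer, 1982, 280--356.

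\bibitem[Mum]{Mumford} D.~Mumford, \emph{A note of Shimura's paper ``Discontinuous groups and abelian varieties''}, Math. Ann. \textbf{181} (1969), 345--351.

\bibitem[NSW]{NSW} J.~Neukirch, A.~Schmidt, and K.~Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.

\bibitem[Noo]{Noot} R.~Noot, \emph{Abelian varieties---Galois representation and properties of ordinary reduction}, Compositio Math. \textbf{97} (1995), 161--171.

\bibitem[Pin]{Pink} R.~Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford--Tate conjecture}, J. Reine Angew. Math. \textbf{495} (1998), 187--237.

\bibitem[PR]{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem[Ser]{Serre} J.-P. Serre, \emph{\OE uvres. Collected papers IV}, Springer, 2000.

\bibitem[SZ]{SZ} A.~Silverberg and Yu.~G. Zarhin, \emph{Connectedness extensions for abelian varieties}, Math. Z. \textbf{228} (1998), 387--403.

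\bibitem[Ste]{Steinberg} R.~Steinberg, \emph{Endomorphisms of linear algebraic groups}, Mem. Amer. Math. Soc. \textbf{80}, 1968.

\bibitem[Tit]{Tits} J.~Tits, \emph{Repr\'esentations lin\'eaires irr\'eductibles d'un groupe r\'eductif sur un corps quelconque}, J. Reine Angew. Math. \textbf{247} (1971), 196--220.

\end{thebibliography}

\end{document}
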